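\documentclass[a4paper,reqno,10pt,oneside]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S^{N-1}}
\newcommand{\E}{\mathcal E}
\newcommand{\Per}{\mathcal P}
\newcommand{\Ri}{\mathcal R}
\newcommand{\V}{\mathcal V}
\newcommand{\Ex}{\mathbb E}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title[Nonradial minimizers for the liquid drop problem]{Existence of nonradial minimizers for the liquid drop problem in high dimensions}
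\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the problem of minimizing the sum of the perimeter and of a Riesz energy among sets of given volume in $\R^N$. It has been conjectured that the minimizers are balls up to an explicit critical volume, and that none exist beyond it. We prove that both assertions fail in high dimensions, and that radial symmetry itself can be lost: for a range of Riesz exponents and for all volumes near the critical one, minimizers exist and none of them is radially symmetric. The proof combines concentration-compactness with an expansion of the energy on a class of star-shaped domains. For the Newtonian kernel we disprove the conjecture in every dimension $N\ge15$.
\end{abstract}

\maketitle

\section{Introduction}
This paper deals with the shape of the minimizers in Gamow's liquid drop model with a Riesz kernel, and in particular with their symmetry.

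Let $N\ge2$ and $\alpha\in(0,N)$. For a measurable set $\Omega\subset\R^N$ we denote by $\Per(\Omega)$ its perimeter and we put
\[
\Ri(\Omega):=\frac12\int_\Omega\int_\Omega\frac{dz\,dz'}{|z-z'|^{N-\alpha}},\qquad \E(\Omega):=\Per(\Omega)+\Ri(\Omega).
\]
The value $\alpha=2$ gives the Newtonian kernel. For $m>0$ we study the problem
\begin{equation}\label{eq:problem}
E(m):=\inf\{\E(\Omega);\ \Omega\subset\R^N,\ |\Omega|=m\}.
\end{equation}
At fixed volume the ball minimizes $\Per$ and maximizes $\Ri$, so the two terms compete. Let $B^m$ be a ball of volume $m$. There is exactly one volume $m_*$ at which a ball has the same energy as two infinitely distant balls of half its volume. It is determined by
\begin{equation}\label{eq:mstar}
\frac{\Ri(B^{m_*})}{\Per(B^{m_*})}=\kappa_*:=\frac{2^{1/N}-1}{1-2^{-\alpha/N}}.
\end{equation}
The expected description of \eqref{eq:problem} is the following:
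\begin{itemize}
\item[(C1)] for $m\le m_*$ the minimizers are the balls;
\item[(C2)] for $m>m_*$ there is no minimizer.
\end{itemize}
For $N=3$, $\alpha=2$ this conjecture is due to Choksi and Peletier \cite{CP}; for general $N$ and $\alpha$ see \cite{CMT,FN}. Balls are known to be the minimizers for small volumes \cite{KM1,KM2,J,BC,F2M3}, and nonexistence for large volumes is known if $N-\alpha\le2$ \cite{KM2,LO,FN}. When $N-\alpha$ is sufficiently small, every minimizer is a ball \cite{KM1,BC}. A proof of the conjecture for $N=3$, $\alpha=2$ has been announced in \cite{CG}. For arbitrary parameters one has the following result (see \cite[Theorem 1]{FN}).

\begin{theorem}[Frank--Nam]\label{thm:FN}
For all $N\ge2$, $\alpha\in(0,N)$ and $0<m\le m_*$, the infimum $E(m)$ is achieved.
\end{theorem}

Nonspherical critical points were constructed in \cite{F}, and nonspherical minimizers were found in \cite{BMP} for Yukawa and truncated Coulomb kernels. For Riesz kernels we know of no earlier example of a minimizer other than a ball. Our first main result provides minimizers which are not even radial. We call a set \emph{radial} if, up to a null set, it is invariant under all rotations about some point.

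\begin{theorem}\label{thm:main}
There exist absolute constants $C_0,c_0>0$ and $\varepsilon_0\in(0,1)$ such that, if
\begin{equation}\label{eq:range}
C_0N^{2/3}\le\alpha\le c_0N,
\end{equation}
then there is $\overline m>m_*$ with the following property. For every $m\in[(1-\varepsilon_0)m_*,\overline m]$:
\begin{itemize}
\item[(i)] the infimum $E(m)$ is achieved;
\item[(ii)] no minimizer for $E(m)$ is radial.
\end{itemize}
In particular both {\rm(C1)} and {\rm(C2)} are false.
\end{theorem}

Our strategy is the one devised by Iacopetti, Pacella and Weth \cite{IPW} for the torsional energy and the perimeter in nonconvex cones (see also \cite{A}). One restricts the functional to strictly star-shaped sets and finds there an explicit condition under which the radial candidate is not optimal. Separately, one obtains a minimizer by concentration-compactness from a strict inequality against the problem at infinity. That minimizer must then be nonradial.

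In \cite{IPW} the first step is a computation of the second variation, which gives a condition on an eigenvalue. In the present problem the second variation at the ball does not detect the loss of minimality (Remark \ref{rem:second}). We therefore let the dimension grow and deform the ball on the scale $N^{-1/2}$, by means of the domains
\begin{equation}\label{eq:Omegaw}
\Omega_w:=\Big\{z\in\R^N;\ |z|^2<1+\frac2N\,w(\sqrt N z_1)\Big\},\qquad w:\R\to\R.
\end{equation}
On this scale the whole energy, and not only its quadratic part, can be computed to leading order (Theorem \ref{thm:expansion}). It depends on two numbers: the deficit $\delta(w)$ in the Gaussian logarithmic Sobolev inequality, and the variance $\V(w)$ of a rescaled mean curvature (Definition \ref{def:profile}). The eigenvalue condition of \cite{IPW} is replaced by
\begin{equation}\label{eq:condition}
\V(w)<\delta(w)\big(\log2-\delta(w)\big).
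\end{equation}
One ball corresponds to $(\delta,\V)=(0,0)$, and two distant equal balls correspond to $(\delta,\V)=(\log 2,0)$. In the Appendix we show that \eqref{eq:condition} holds for two balls joined by a suitable neck. Thus the unstable configuration is the one at infinity, and at $m=m_*$ it has the same energy as the ball.

The upper bound in \eqref{eq:range} is the one which makes the expansion valid. The lower bound ensures that the energy gained by the neck exceeds anything that a radial set can gain over the ball (Lemma \ref{lem:radial}). Radial sets can indeed do better than the ball. This leads to our second result, which has a weaker conclusion and a much simpler proof, and which covers the Newtonian kernel.

\begin{theorem}\label{thm:shell}
There is an absolute constant $C_1>0$ such that the following holds. Assume that either
\begin{itemize}
\item[(a)] $\alpha=2$ and $N\ge15$, or
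\item[(b)] $1\le\alpha\le N-C_1\log N$.
\end{itemize}
Then for all $m$ in a neighborhood of $m_*$ the infimum $E(m)$ is achieved, and no minimizer is a ball. In particular both {\rm(C1)} and {\rm(C2)} are false.
\end{theorem}

The constants in Theorem \ref{thm:main} are not optimized, and \eqref{eq:range} forces $N$ to be very large. We do not identify the minimizers, and we do not know whether nonradial ones occur for $\alpha=2$.

Several ingredients come from elsewhere. The existence criterion of Section \ref{sec:existence} is the argument of Frank and Nam \cite{FN}, together with the compactness method of \cite{Li,FL}. The expression of $\Ri$ through powers of chords is classical \cite{S}. The rescaled mean curvature appears in the large dimension limit of black holes \cite{ESSTT}. The opening of a neck between two spheres of too large curvature is known from models of vesicles \cite{SBL}. Hollow drops have long been considered in nuclear physics \cite{W}.

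The plan of the paper is the following. Section \ref{sec:prelim} collects some formulas on chords. Section \ref{sec:star} describes the domains \eqref{eq:Omegaw}, and Section \ref{sec:expansion} contains the expansion of their energy. In Section \ref{sec:condition} we show that \eqref{eq:condition} excludes all radial sets. Section \ref{sec:existence} is about existence, and Theorem \ref{thm:main} is deduced in Section \ref{sec:proof}. Theorem \ref{thm:shell} is proved in Section \ref{sec:shell}. The Appendix gives a function satisfying \eqref{eq:condition}.

\section{Notation and preliminary formulas}\label{sec:prelim}
We write $B_r$ for the ball of radius $r$ centered at the origin, $\omega_N:=|B_1|$ and $\Per_m:=\Per(B^m)$. We denote by $\sigma$ the uniform probability measure on $\Sph$, and by $\Omega^m$ the dilation of $\Omega$ having volume $m$. Since $\Per$ and $\Ri$ are homogeneous of degrees $N-1$ and $N+\alpha$,
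\begin{equation}\label{eq:kappa}
\E(B^m)=(1+\kappa(m))\Per_m,\qquad \kappa(m):=\kappa_*\,(m/m_*)^{(1+\alpha)/N}.
\end{equation}

Let $\Omega$ be a bounded smooth open set with inner unit normal $n$. For $\theta\in\Sph$ we set $L_1(\theta):=|\Omega|$ and
\[
L_p(\theta):=p(p-1)\int_\Omega\int_0^\infty\chi_\Omega(z+u\theta)\,u^{p-2}\,du\,dz\qquad(p>1).
\]
We put $M_p(\Omega):=\int L_p\,d\sigma$. In polar coordinates,
\begin{equation}\label{eq:MR}
M_{1+\alpha}(\Omega)=\frac{2\alpha(1+\alpha)}{N\omega_N}\,\Ri(\Omega).
\end{equation}
Suppose that every line parallel to $\theta$ meets $\Omega$ in an interval. By Fubini's theorem and the area formula,
\begin{equation}\label{eq:chord}
L_p(\theta)=\int_{\partial\Omega}\ell(z,\theta)^p\,(\theta\cdot n)_+\,d\mathcal H_{N-1}(z),
\end{equation}
where $\ell(z,\theta)$ is the length of the chord starting from $z$ in the direction $\theta$. For an arbitrary direction we still have
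\begin{equation}\label{eq:crude}
0\le L_p(\theta)\le(\operatorname{diam}\Omega)^p\,\Per(\Omega).
\end{equation}
In the unit ball $\ell=2\,\theta\cdot n$. Hence
\begin{equation}\label{eq:ballM}
M_p(B_1)=2^pc_p\,\Per(B_1),\qquad c_p:=\int(\theta_1)_+^{p+1}\,d\sigma.
\end{equation}
We shall use the normalized quantities
\[
Q_p(\Omega):=\frac{M_p(\Omega)}{2^pc_p\,\Per(\Omega)}.
\]
Thus $Q_p(B_r)=r^p$ and $Q_1(\Omega)=N|\Omega|/\Per(\Omega)$.

\begin{lemma}\label{lem:identity}
Let $p=1+\alpha$ and let $r$ be defined by $|\Omega|=|B_r|$. Set
\[
a:=\log r-\log Q_1(\Omega),\qquad \Delta:=\log Q_p(\Omega)-p\log Q_1(\Omega).
\]
Then $\E(\Omega^m)=\big(e^a+\kappa(m)\,e^{-\alpha a+\Delta}\big)\Per_m$ for every $m>0$.
\end{lemma}
\begin{proof}
We have $\Per(\Omega)/\Per(B_r)=r/Q_1=e^a$. By \eqref{eq:MR}, $\Ri(\Omega)/\Ri(B_r)=e^aQ_p/r^p=e^{a-pa+\Delta}$. Both ratios are invariant under dilations.
\end{proof}

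Next we fix $p\ge1$ and two orthogonal unit vectors $n,T$. We give $\Sph$ the probability measure $c_p^{-1}(\theta\cdot n)_+^{p+1}d\sigma$, and we put
\begin{equation}\label{eq:ts}
t:=\theta\cdot n,\qquad s:=\sqrt N\,\theta\cdot T,\qquad \eta:=p/N.
\end{equation}

\begin{lemma}\label{lem:moments}
Let $N\ge3$. The law of $(t,s)$ does not depend on $n,T$, it is even in $s$, and
\begin{equation}\label{eq:moments}
\Ex[t^{2i}s^{2j}]=N^j\,\frac{(2j-1)!!\,\prod_{k=1}^{i}(p+2k)}{\prod_{k=0}^{i+j-1}(N+p+1+2k)}.
\end{equation}
In particular $\Ex\,t^{2i}\le C_i\eta^i$ and $\Ex\,e^{s^2/4}\le\sqrt2$. Moreover, if $\eta\le1/2$,
\begin{equation}\label{eq:cp}
c_p\ge\frac1{2N}\Big(\frac{\sqrt\eta}{e}\Big)^p.
\end{equation}
\end{lemma}
\begin{proof}
The triple $(t^2,s^2/N,1-t^2-s^2/N)$ has the Dirichlet distribution with parameters $(\frac{p+2}2,\frac12,\frac{N-2}2)$. This gives \eqref{eq:moments}. Hence the moments of $s^2$ are at most those of the square of a standard Gaussian.

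For \eqref{eq:cp}, observe that $\int t_+\,d\sigma\ge\int t_+^2\,d\sigma=\frac1{2N}$. The proportion of the measure $t_+\,d\sigma$ carried by $\{t>\sqrt\eta\}$ equals $(1-\eta)^{(N-1)/2}$, which is at least $e^{-p}$.
\end{proof}

\section{Chords of axially symmetric star-shaped domains}\label{sec:star}
Let $\gamma$ be the standard Gaussian measure on $\R$.

\begin{definition}\label{def:profile}
A function $w\in C^\infty(\R)$ is an \emph{admissible profile} if $w-Xw'$ and the derivatives of $w$ of orders $1$ to $5$ are bounded. For such $w$ we put
\[
\av\phi:=\frac{\int\phi\,e^w\,d\gamma}{\int e^w\,d\gamma},\qquad K:=w''-Xw'+\tfrac12(w')^2+w,
\]
\[
\delta(w):=\log\int e^w\,d\gamma-\av K,\qquad \V(w):=\av{K^2}-\av K^2.
\]
\end{definition}

An integration by parts gives $\av K=\av w-\frac12\av{(w')^2}$. So $\delta(w)$ is the deficit of the normalized density $e^w$ in the logarithmic Sobolev inequality of Gross \cite{G}.

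In this section and in the next one $w$ is a fixed admissible profile, $N$ is large, and the constants depend only on $w$. For $z\in\R^N$ we write $X=\sqrt Nz_1$, and we introduce the following functions of $X$:
\[
Y:=X-w',\qquad K_0:=K-w'',\qquad \rho:=\sqrt{1+2K_0/N}.
\]
Note that $K_0$ is bounded. Let $\mu$ be the surface measure on $\partial\Omega_w$, normalized to have mass one.

\begin{lemma}\label{lem:geometry}
The domain $\Omega_w$ is smooth and strictly star-shaped, its diameter is at most $3$, and its inner normal satisfies
\begin{equation}\label{eq:n1}
n_1=-\frac{Y}{\sqrt N\rho}.
\end{equation}
Moreover $\int e^{X^2/16}d\mu\le C$. For every continuous $\phi$ of polynomial growth we have, as $N\to\infty$,
\begin{equation}\label{eq:limits}
\int\phi(X)\,d\mu\to\av\phi,\qquad \frac{|\Omega_w|}{\omega_N}\to\int e^w\,d\gamma.
\end{equation}
\end{lemma}
\begin{proof}
We have $\Omega_w=\{F<0\}$, with $F(z):=|z|^2-1-\frac2Nw(X)$. Since $|w|\le C(1+|X|)$, the set $\{F\le0\}$ is contained in $B_{3/2}$, and $F(0)<0$. Moreover $\nabla F=2(z-N^{-1/2}w'e_1)$. Hence on $\{F=0\}$
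\[
|\nabla F|=2\rho,\qquad z\cdot\nabla F=2+\tfrac2N(2w-Xw')=2+O(N^{-1/2}).
\]
The first assertions follow.

Put $W:=X^2/2-w$, so that $W\ge X^2/4-C$. The section of $\Omega_w$ at $X$ is a ball of squared radius $(1-2W/N)_+$. Therefore the law of $X$ under $\mu$ has density proportional to $\rho\,(1-2W/N)_+^{(N-3)/2}$, and
\[
|\Omega_w|=\frac{\omega_{N-1}}{\sqrt N}\int(1-2W/N)_+^{(N-1)/2}\,dX.
\]
Both this density and this integrand are bounded by $Ce^{-X^2/8}$, and they converge pointwise to $e^{-W}$. Since $\omega_{N-1}/\omega_N\sim\sqrt{N/2\pi}$, we conclude by dominated convergence.
\end{proof}

The domain $\Omega_w$ need not be convex, but almost all of its chords behave as in a convex set. We fix $\vartheta\in(0,1)$ with $\vartheta^2\sup|w''|\le1/2$, and we call $\theta$ a \emph{good} direction if $|\theta_1|\le\vartheta$.

\begin{lemma}\label{lem:chordlength}
If $\theta$ is good, every line parallel to $\theta$ meets $\Omega_w$ in an interval. If moreover $z\in\partial\Omega_w$ and $t=\theta\cdot n>0$, then $\ell=\ell(z,\theta)$ satisfies
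\begin{equation}\label{eq:ell}
\ell=\frac{2\rho\,t}{1-\zeta},\qquad \zeta:=2\theta_1^2\int_0^1(1-u)\,w''\big(X+u\sqrt N\,\ell\,\theta_1\big)\,du,\qquad |\zeta|\le\frac12.
\end{equation}
\end{lemma}
\begin{proof}
The second derivative of $F$ in the direction $\theta$ is $2-2\theta_1^2w''\ge1$, so $F$ is strictly convex along the line. By Taylor's formula, $0=F(z+\ell\theta)=-2\rho t\ell+(1-\zeta)\ell^2$.
\end{proof}

\section{Expansion of the energy under the volume constraint}\label{sec:expansion}
In this section the limits are taken as $\eta=p/N\to0$, uniformly with respect to $p\ge1$. Since $1/N\le\eta$, this implies $N\to\infty$.

\begin{proposition}\label{prop:Q}
There are numbers $A_N$, independent of $p$, such that $A_N\to\av K$ and
\begin{equation}\label{eq:Q}
\log Q_p(\Omega_w)=\eta A_N+\frac{\eta^2}{2}\,\V(w)+o(\eta^2).
\end{equation}
\end{proposition}
\begin{proof}
We choose $z\in\partial\Omega_w$ with law $\mu$, and then $\theta$ with law $c_p^{-1}(\theta\cdot n)_+^{p+1}d\sigma$. Let $T$ be a unit tangent vector at $z$ such that $e_1=n_1n+\sqrt{1-n_1^2}\,T$, and let $t,s$ be as in \eqref{eq:ts}. By Lemma \ref{lem:moments} the pair $(t,s)$ is independent of $z$. We define
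\[
U:=N\log\frac{\rho}{1-\zeta}\quad\text{if $\theta$ is good},\qquad U:=0\quad\text{otherwise}.
\]
The proof is divided into four steps.

\medskip
\noindent\textbf{Step 1:} $Q_p(\Omega_w)=\Ex\,e^{\eta U}+O(e^{-cN})$, and $\theta$ is good with probability $1-O(e^{-cN})$.

\medskip
By \eqref{eq:chord} and \eqref{eq:ell}, the good directions contribute exactly $\Ex[e^{\eta U}\chi_{\{\theta\text{ good}\}}]$ to $Q_p$. Recall that $\sigma(\{|\theta_1|>\vartheta\})\le2e^{-N\vartheta^2/2}$. By \eqref{eq:crude} and \eqref{eq:cp}, both the contribution of the other directions and their probability are at most
\[
\Big(\frac32\Big)^p\,\frac{2e^{-N\vartheta^2/2}}{c_p}\le4N\exp\Big\{N\Big(\eta\log\frac5{\sqrt\eta}-\frac{\vartheta^2}2\Big)\Big\}.
\]
This is $O(e^{-cN})$ when $\eta$ is small. Note that $e^{-cN}=o(\eta^k)$ for every $k$.

\medskip
\noindent\textbf{Step 2:} Reduction to the mean and the variance of $U$.

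\medskip
Put $\xi:=\sqrt N\theta_1$. By \eqref{eq:n1},
\begin{equation}\label{eq:xi}
\xi=-\frac{tY}\rho+s\sqrt{1-n_1^2}.
\end{equation}
Since $N|\zeta|\le C\xi^2$ and $|\zeta|\le1/2$, we get $|U|\le C(1+X^2+s^2)$. Lemmas \ref{lem:moments} and \ref{lem:geometry} then give $\Ex\,e^{c|U|}\le C$ for some $c>0$. Expanding the exponential and using Step 1, we obtain
\begin{equation}\label{eq:cumulant}
\log Q_p(\Omega_w)=\eta\,\Ex U+\frac{\eta^2}2\operatorname{Var}U+O(\eta^3).
\end{equation}
The same lemmas show that each moment of $\Gamma:=1+|X|+|s|+t/\sqrt\eta$ is bounded uniformly in $p$ and $N$. We shall write $O^*(\epsilon)$ for a random variable bounded by $C\epsilon\,\Gamma^C$. For instance $t=O^*(\eta^{1/2})$ and, by \eqref{eq:xi},
\begin{equation}\label{eq:xi2}
\xi=s-tY+O^*(\eta).
\end{equation}

\medskip
\noindent\textbf{Step 3:} $\Ex U=A_N-\eta\av{(w'')^2}+o(\eta)$.

\medskip
Let $\theta$ be good. By \eqref{eq:ell}, the increment $h:=\sqrt N\ell\theta_1=\ell\xi$ satisfies $h=2t\xi+O^*(\eta^{3/2})$. Taylor's formula gives
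\begin{align*}
N\zeta&=\xi^2\Big(w''+\frac h3\,w'''+\frac{h^2}{12}\,w''''+O(|h|^3)\Big)\\
&=\xi^2w''+\frac23\,t\xi^3w'''+\frac13\,t^2\xi^4w''''+O^*(\eta^{3/2}),
\end{align*}
where the derivatives of $w$ are evaluated at $X$. In particular $N\zeta=s^2w''+O^*(\eta^{1/2})$. Moreover $U=N\log\rho+N\zeta+\frac1{2N}(N\zeta)^2+O^*(\eta^2)$. Using \eqref{eq:xi2} we arrive at
\begin{equation}\label{eq:U}
U=N\log\rho+\xi^2w''+\frac23\,(ts^3-3t^2s^2Y)\,w'''+\frac13\,t^2s^4w''''+\frac{s^4(w'')^2}{2N}+O^*(\eta^{3/2}).
\end{equation}
If $\theta$ is not good, then $U$ and the explicit terms in \eqref{eq:U} are $O^*(1)$. By Step 1 and the Cauchy--Schwarz inequality, these directions produce only exponentially small errors in the first two moments of $U$.

From \eqref{eq:moments} and \eqref{eq:xi} we have
\[
\Ex[\xi^2\,|\,z]=\frac{N\big(1+(p+1)n_1^2\big)}{N+p+1}=1+\frac{p+1}N(Y^2-1)+O^*(\eta^2),
\]
\[
\Ex[ts^3]=0,\qquad \Ex[t^2s^2]=\frac{p+2}N+O(\eta^2),\qquad \Ex[t^2s^4]=\frac{3(p+2)}N+O(\eta^2),
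\]
and $\Ex s^4=3+O(\eta)$. Taking the expectation in \eqref{eq:U} we find
\[
\Ex U=A_N+\eta\int\big[(Y^2-1)w''+w''''-2Yw'''\big]\,d\mu+O(\eta^{3/2}),
\]
where
\[
A_N:=\int\Big\{N\log\rho+w''+\frac1N\Big[(Y^2-1)w''+2w''''-4Yw'''+\frac32(w'')^2\Big]\Big\}\,d\mu.
\]
The number $A_N$ does not depend on $p$, and $A_N\to\av{K_0+w''}=\av K$ by \eqref{eq:limits}.

Integration by parts gives $\av{\phi'}=\av{Y\phi}$. We apply this with $\phi=w'''$ and with $\phi=Yw''$. Since $Y'=1-w''$, we get
\[
\av{w''''}=\av{Yw'''}=\av{(Y^2-1+w'')\,w''}.
\]
Hence $\av{(Y^2-1)w''+w''''-2Yw'''}=-\av{(w'')^2}$, and Step 3 follows from \eqref{eq:limits}.

\medskip
\noindent\textbf{Step 4:} Conclusion.

\medskip
By \eqref{eq:U}, for good directions $U=K_0+s^2w''+O^*(\eta^{1/2})$. The variables $s$ and $X$ are independent, $\Ex s^2\to1$ and $\Ex s^4\to3$. Therefore
\[
\operatorname{Var}U=\V(w)+2\av{(w'')^2}+o(1).
\]
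We insert this and Step 3 into \eqref{eq:cumulant}. The two terms containing $\av{(w'')^2}$ cancel, and \eqref{eq:Q} follows.
\end{proof}

We can now compare $\Omega_w$ with the ball of the same volume.

\begin{theorem}\label{thm:expansion}
Let $w$ be an admissible profile, let $\alpha\ge1$, and let $m=e^\tau m_*$ with $|\tau|\le1$. Then, as $\alpha/N\to0$ and uniformly in $\tau$,
\begin{equation}\label{eq:expansion}
\frac{\E(\Omega_w^m)-\E(B^m)}{\Per_m}=\frac{1+\alpha}{2N^2}\Big[\V(w)-\delta(w)\big(\log2+2\tau-\delta(w)\big)+o(1)\Big].
\end{equation}
\end{theorem}
\begin{proof}
Let $p=1+\alpha$, so that $p\le2\alpha$, and let $a,\Delta$ be as in Lemma \ref{lem:identity}. We apply Proposition \ref{prop:Q} with the exponents $p$ and $1$. Together with \eqref{eq:limits}, it gives
\[
d:=Na=\delta(w)+o(1),\qquad \Delta=\frac{p\alpha}{2N^2}\big(\V(w)+o(1)\big).
\]
By \eqref{eq:mstar} and \eqref{eq:kappa},
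\begin{equation}\label{eq:kappaexp}
\kappa:=\kappa(m)=\frac1\alpha\Big(1+\eta\Big(\frac{\log2}2+\tau\Big)+O(\eta^2)\Big).
\end{equation}
According to Lemma \ref{lem:identity}, the left-hand side of \eqref{eq:expansion} equals
\[
\big[e^a-1-\kappa(1-e^{-\alpha a})\big]+\kappa e^{-\alpha a}(e^\Delta-1).
\]
The last term is $\frac p{2N^2}(\V(w)+o(1))$. The term in square brackets is
\[
\frac dN\Big[1+\frac d{2N}-\Big(1+\eta\Big(\frac{\log2}2+\tau\Big)-\frac{\alpha d}{2N}\Big)+O(\eta^2)\Big]
=\frac p{2N^2}\big[d\,(d-\log2-2\tau)+O(\eta)\big].
\]
Adding the two terms we obtain \eqref{eq:expansion}.
\end{proof}

\begin{remark}\label{rem:second}
Let $\phi\in C_c^\infty(\R)$, and let $\phi_k$ be its coefficients in the orthonormal basis of Hermite polynomials. For $w=\epsilon\phi$, the limit of the bracket in \eqref{eq:expansion} is
\[
\epsilon^2\sum_{k\ge1}(k-1)\Big(k-1-\tau-\frac{\log2}2\Big)\phi_k^2+O(\epsilon^3).
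\]
This quadratic form is nonnegative for $\tau\le1-\frac12\log2$, and in particular at $m=m_*$. This is why we look for competitors far from the ball.
\end{remark}

\section{A condition for symmetry breaking}\label{sec:condition}
We first estimate how much energy a radial set can save with respect to the ball.

\begin{lemma}\label{lem:radial}
Let $N\ge2$ and $\alpha\in(0,N)$. Every radial set $\Omega$ of volume $m$ satisfies
\[
\E(\Omega)\ge\E(B^m)-\kappa(m)^2\,\Per_m.
\]
\end{lemma}
\begin{proof}
Let $|B_r|=m$. We may assume that $\Omega$ is centered at the origin, that it has finite perimeter, and that it is not equivalent to $B_r$. Then $\chi_\Omega(z)=u(|z|)$, where $u$ takes the values $0$ and $1$ and has finitely many jumps in $[\epsilon,\infty)$ for each $\epsilon>0$.

Let $r_1\in(0,r]$ be the essential supremum of $\{x<r;\ u(x)=0\}$, and put $y:=(r_1/r)^N$. Since $|\Omega\setminus B_r|>0$, the function $u$ jumps down at some $r_2>r$, and it jumps up somewhere in $[r_1,r_2)$. Hence
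\[
\Per(\Omega)\ge N\omega_N(r^{N-1}+r_1^{N-1})\ge(1+y)\,\Per_m.
\]
Moreover $B_r\setminus\Omega\subset B_{r_1}$ up to a null set, so $\Ri(B_r\setminus\Omega)\le y\,\Ri(B_r)$. The Riesz kernel is positive definite, and thus $\sqrt\Ri$ satisfies the triangle inequality. It follows that
\[
\Ri(\Omega)\ge\Ri(\Omega\cap B_r)\ge(1-\sqrt y)^2\,\Ri(B_r)\ge(1-2\sqrt y)\,\Ri(B_r).
\]
Therefore $\E(\Omega)-\E(B^m)\ge(y-2\kappa(m)\sqrt y)\Per_m\ge-\kappa(m)^2\Per_m$.
\end{proof}

\begin{theorem}\label{thm:breaking}
Let $w$ be an admissible profile satisfying \eqref{eq:condition}. There exist $C_0,c_0,\tau_0>0$, depending only on $w$, such that if \eqref{eq:range} holds and $e^{-\tau_0}m_*\le m\le e\,m_*$, then
\[
\E(\Omega_w^m)<\E(\Omega)\quad\text{for every radial set $\Omega$ with $|\Omega|=m$.}
\]
\end{theorem}
\begin{proof}
Put $\beta:=\delta(w)(\log2-\delta(w))-\V(w)$. Since $\V(w)\ge0$, condition \eqref{eq:condition} gives $0<\delta(w)<\log2$ and $0<\beta<1$. We take $\tau_0:=\beta/4$. Then for $\tau\ge-\tau_0$
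\[
\V(w)-\delta(w)\big(\log2+2\tau-\delta(w)\big)\le-\beta/2.
\]
By Theorem \ref{thm:expansion} and \eqref{eq:kappaexp} there is $c_0>0$ such that, for $1\le\alpha\le c_0N$ and $-\tau_0\le\tau\le1$,
\[
\E(\Omega_w^m)\le\E(B^m)-\frac{\beta\alpha}{8N^2}\,\Per_m,\qquad \kappa(m)\le\frac2\alpha.
\]
In view of Lemma \ref{lem:radial} it suffices to have $\beta\alpha^3>32N^2$. This holds, together with $\alpha\ge1$, if we choose $C_0>(32/\beta)^{1/3}$.
\end{proof}

\section{Existence of minimizers beyond the critical volume}\label{sec:existence}
Here $N\ge2$ and $\alpha\in(0,N)$ are arbitrary. The next criterion is what the proof of Theorem \ref{thm:FN} in \cite{FN} yields. We need it also for $m>m_*$, so we give the details.

\begin{theorem}\label{thm:existence}
If
\begin{equation}\label{eq:strict}
E(m)<(1+\kappa_*)\,\Per_m,
\end{equation}
then $E(m)$ is achieved.
\end{theorem}
\begin{proof}
Set $i:=1-1/N\in(0,1)$ and $j:=1+\alpha/N\in(1,2)$. By dilation, $E(xm)\le\max\{x^i,x^j\}E(m)$ for all $x,m>0$. Hence $E$ is continuous.

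\medskip
\noindent\textbf{Step 1:} For $x\in[0,1]$ it holds that
\[
f(x):=x^i+(1-x)^i-1-\kappa_*\big(1-x^j-(1-x)^j\big)\ge0.
\]

By symmetry we may take $x\le1/2$. We have $f(0)=f(1/2)=f'(1/2)=0$, and
\[
f''=\kappa_*\,j(j-1)\,G_j-i(1-i)\,G_i,\qquad G_c(x):=x^{c-2}+(1-x)^{c-2}.
\]
Writing $e^{2u}=(1-x)/x$, we see that
\[
\frac{G_i}{G_j}=\big(x(1-x)\big)^{(i-j)/2}\,\frac{\cosh((2-i)u)}{\cosh((2-j)u)}
\]
is decreasing in $x\in(0,1/2]$. Thus there is $x_0\in[0,1/2]$ such that $f$ is concave on $[0,x_0]$ and convex on $[x_0,1/2]$. On the second interval $f$ lies above its tangent at $1/2$, so it is nonnegative there. By concavity it is nonnegative on the first interval as well.

\medskip
\noindent\textbf{Step 2:} $E(m)<E(xm)+E((1-x)m)$ for every $x\in(0,1)$.

\medskip
Let $|\Omega|=xm$. Dilating $\Omega$ to volume $m$ and using the isoperimetric inequality, we get
\[
x^jE(m)\le\E(\Omega)-(1-x^{j-i})\Per(\Omega)\le\E(\Omega)-(x^i-x^j)\Per_m.
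\]
Hence $E(xm)\ge x^j(E(m)-\Per_m)+x^i\Per_m$. We add the same inequality for $1-x$. By \eqref{eq:strict} and Step 1,
\begin{align*}
E(xm)+E((1-x)m)-E(m)&\ge\big(x^i+(1-x)^i-1\big)\Per_m-\big(1-x^j-(1-x)^j\big)(E(m)-\Per_m)\\
&>f(x)\,\Per_m\ge0.
\end{align*}

\medskip
\noindent\textbf{Step 3:} A minimizing sequence $(\Omega_k)_k$ cannot vanish.

\medskip
For every unit cube $Q$ we have $|\Omega_k\cap Q|^{1-1/N}\le C(|\Omega_k\cap Q|+\Per(\Omega_k;Q))$. Summing over a tiling of $\R^N$ gives
\[
m\le C\,(m+\Per(\Omega_k))\sup_Q|\Omega_k\cap Q|^{1/N}.
\]
Therefore, after translations and along a subsequence, $\Omega_k$ converges in $L^1_{\rm loc}$ to a set $\Omega$ of volume $m'\in(0,m]$.

\medskip
\noindent\textbf{Step 4:} Dichotomy is excluded and $\Omega$ is a minimizer.

\medskip
Suppose that $m'<m$. Choose $R_k\to\infty$ so slowly that $|(\Omega_k\triangle\Omega)\cap B_{R_k+1}|\to0$. Then $|\Omega_k\cap(B_{R_k+1}\setminus B_{R_k})|\to0$. By the coarea formula there are $r_k\in(R_k,R_k+1)$ such that
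\[
\Per(\Omega_k\cap B_{r_k})+\Per(\Omega_k\setminus B_{r_k})\le\Per(\Omega_k)+o(1).
\]
The kernel is positive, so the same inequality holds for $\E$. The volumes of the two pieces tend to $m'$ and $m-m'$. Hence $E(m')+E(m-m')\le E(m)$, which contradicts Step 2.

Thus $|\Omega|=m$. The lower semicontinuity of the perimeter and Fatou's lemma give $\E(\Omega)=E(m)$.
\end{proof}

\begin{corollary}\label{cor:existence}
If $E(m_*)<\E(B^{m_*})$, there is $\overline m>m_*$ such that $E(m)$ is achieved for all $m\in(0,\overline m]$.
\end{corollary}
\begin{proof}
For $m<m_*$, inequality \eqref{eq:strict} follows from \eqref{eq:kappa}. For $m=m_*$ it is the assumption. By the continuity of $E$ it persists for slightly larger volumes.
\end{proof}

\section{Proof of Theorem \ref{thm:main} and properties of the minimizers}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $w$ be the profile of Example \ref{ex:neck}. Let $C_0,c_0,\tau_0$ be the corresponding constants in Theorem \ref{thm:breaking}, and put $\varepsilon_0:=1-e^{-\tau_0}$.

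Assume \eqref{eq:range}. For $(1-\varepsilon_0)m_*\le m\le e\,m_*$ every radial set of volume $m$ has energy larger than $E(m)$. In particular $E(m_*)<\E(B^{m_*})$. Corollary \ref{cor:existence} then gives $\overline m$, which we may take smaller than $e\,m_*$. Both (i) and (ii) follow.
\end{proof}

\begin{remark}
By the regularity theory for \eqref{eq:problem} with $\alpha>1$ (see \cite{BC,KM2}), these minimizers are bounded and connected, and their boundary is regular outside a set of Hausdorff dimension at most $N-8$. On the regular part they solve the equation
\[
H(z)+\int_\Omega\frac{dz'}{|z-z'|^{N-\alpha}}=\text{const},
\]
where $H$ is the sum of the principal curvatures.
\end{remark}

\section{Spherical shells and proof of Theorem \ref{thm:shell}}\label{sec:shell}
In high dimensions the potential
\[
\Phi(z):=\int_{B_1}|z-z'|^{\alpha-N}\,dz'
\]
is typically much larger near the center of the ball than on its boundary. It may therefore be convenient to open a cavity. For $r\in(0,1)$ we set
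\[
S_r:=B_1\setminus\overline{B_r},\qquad J(r):=\frac1{r^N\,\Ri(B_1)}\int_{B_r}\Phi\,dz.
\]

\begin{proposition}\label{prop:shell}
Let $\alpha\le N-1$. If
\begin{equation}\label{eq:shellcond}
\kappa(m)\Big(J(r)-r^\alpha-1-\frac\alpha N\Big)>\frac1r+1-\frac1N,
\end{equation}
then $\E(S_r^m)<\E(B^m)$.
\end{proposition}
\begin{proof}
Put $y:=r^N$, $\kappa:=\kappa(m)$ and $J:=J(r)$. We have
\[
|S_r|=(1-y)\,\omega_N,\qquad \Per(S_r)=\Big(1+\frac yr\Big)\Per(B_1),\qquad \Ri(S_r)=(1-yJ+yr^\alpha)\,\Ri(B_1).
\]
By scaling, the inequality to be proved reads
\[
\Big(1+\frac yr\Big)(1-y)^{\frac{1+\alpha}N}+\kappa\,(1-yJ+yr^\alpha)<(1+\kappa)(1-y)^{1+\frac\alpha N}.
\]
By Bernoulli's inequality the first term is at most $1+\frac yr-\frac{1+\alpha}Ny$, and the right-hand side is at least $(1+\kappa)\big(1-(1+\frac\alpha N)y\big)$. So \eqref{eq:shellcond} is sufficient.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shell}]
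It is enough to verify \eqref{eq:shellcond} at $m=m_*$ for some $r$. Indeed, the inequality $E(m)<\E(B^m)$ then holds near $m_*$ by continuity, and Corollary \ref{cor:existence} applies.

\medskip
(a) For $\alpha=2$ the potential is a multiple of $N-(N-2)|z|^2$ in $B_1$, and $2\Ri(B_1)=\int_{B_1}\Phi$. This gives $J(r)=\frac12\big(N+2-(N-2)r^2\big)$. With $r=1/2$, condition \eqref{eq:shellcond} becomes
\[
\kappa_*\Big(\frac{3N}8-\frac2N\Big)+\frac1N>3.
\]
Here $\kappa_*=x^2/(x+1)$, with $x=2^{1/N}\ge1+\frac{\log2}N$. By convexity,
\[
\kappa_*\ge\frac12+\frac34(x-1)\ge\frac12+\frac{0.519}N.
\]
Hence the left-hand side is at least $\frac{3N}{16}+0.194-\frac{1.04}{N^2}$. This exceeds $3.001$ for $N\ge15$.

\medskip
(b) If $C_1$ is large, the assumption forces $N$ to be large and $\alpha\le N-1$. Let $p=1+\alpha\ge2$ and $r=1/p$. For $z\in B_r$ the ball $B_1$ contains the ball of center $z$ and radius $1-r$. Therefore
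\[
\Phi(z)\ge\frac{N\omega_N}\alpha(1-r)^\alpha\ge\frac{N\omega_N}{e\alpha}.
\]
Put $g(x):=\int(2\theta_1)_+^x\,d\sigma$. By \eqref{eq:MR} and \eqref{eq:ballM}, $\Ri(B_1)=(N\omega_N)^2g(p+1)/(4\alpha p)$, and thus
\[
J(r)\ge\frac{4p}{eN\,g(p+1)}.
\]
Since $\kappa_*\ge1/\alpha$, condition \eqref{eq:shellcond} holds as soon as $J(r)>p^2+2$. So it suffices to prove that
\begin{equation}\label{eq:g}
pN\,g(p+1)<2/e.
\end{equation}

For $2\le p\le5$ we have $g(p+1)\le CN^{-3/2}$, and \eqref{eq:g} follows. For larger $p$ we use that $g$ is log-convex, together with three estimates. First, $g(6)\le CN^{-3}$. Second, $g(N)=1$, as one sees by computing $|B_1|$ in polar coordinates centered at a boundary point. Third, the density of $\theta_1$ is at most $\sqrt N(1-t^2)^{(N-3)/2}$, so that for large $N$
\[
g(N/2)\le C\sqrt N\max_{0\le t\le1}\big(2t(1-t^2)\big)^{\frac{N-3}2}=C\sqrt N\Big(\frac4{3\sqrt3}\Big)^{\frac{N-3}2}\le e^{-cN}.
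\]
It follows that $g(x)\le CN^{-3}$ on $[6,N/2]$ and $g(x)\le e^{-2c(N-x)}$ on $[N/2,N]$. If $C_1$ is large we obtain $g(p+1)\le CN^{-3}$ for $5\le p\le N+1-C_1\log N$. This proves \eqref{eq:g}.
\end{proof}

\appendix
\section{A profile satisfying condition \eqref{eq:condition}}
The profiles $w=\pm bX-b^2/2$ describe the unit balls centered at $\pm bN^{-1/2}e_1$, and both have $K\equiv0$. We join them by adding the corresponding functions $e^{w/2}$.

\begin{example}\label{ex:neck}
Let $b=8$, $q:=e^{-b^2/2}$ and
\[
w(X):=2\log\Big(2\cosh\frac{bX}2\Big)-\frac{b^2}2.
\]
Then $w'=b\tanh(bX/2)$ and $w''+\frac12(w')^2=b^2/2$. Writing $u:=b|X|$ and $y:=e^{-u}$, we find
\[
K=\frac{b^2}2+w-Xw'=2\log(1+y)+\frac{2uy}{1+y},\qquad e^w=q\,\frac{(1+y)^2}y,\qquad \int e^w\,d\gamma=2(1+q).
\]
In particular $w$ is admissible. From $\frac y{1+y}\le\log(1+y)\le\frac{2y}{1+y}$ we obtain
\[
e^wK\ge2q\,(1+u),\qquad e^wK^2\le4q\,e^{-u}(2+u)^2.
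\]
We now use $\int|X|\,d\gamma=\sqrt{2/\pi}$, the bound $d\gamma\le(2\pi)^{-1/2}dX$, and $\int_0^\infty e^{-u}(2+u)^2du=10$. They give
\[
\av K\ge\frac{q\,\big(1+b\sqrt{2/\pi}\,\big)}{1+q}\ge7q,\qquad \V(w)\le\av{K^2}\le\frac{20\sqrt{2/\pi}}b\,q\le2q.
\]
Since $\log2-\delta(w)=\av K-\log(1+q)$, we deduce that
\[
6q\le\log2-\delta(w)\le\av{K^2}^{1/2}\le\sqrt{2q}.
\]
Hence $\delta(w)>1/2$, and
\[
\delta(w)\big(\log2-\delta(w)\big)\ge3q>\V(w).
\]
This is \eqref{eq:condition}.
\end{example}

\end{document}
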